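\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\textbf{Theorem}}
\newtheorem{question}{\textbf{Question}}
\newtheorem{proposition}{\textbf{Proposition}}
\newtheorem{lemma}{\textbf{Lemma}}

\def\Z {\mathbb{Z}}
\def\Q {\mathbb{Q}}
\def\R {\mathbb{R}}
\def\C {\mathbb{C}}
\def\K {\mathbb{K}}
\def\E {\mathbb{E}}
\def\QQ {\overline{\Q}}
\def\LL {\mathcal{L}}
\def\a {\alpha}
\def\e {\epsilon}
\DeclareMathOperator{\Li}{Li}

\numberwithin{equation}{section}

\begin{document}

\title[TRANSCENDENTAL VALUES OF POLYLOGARITHMS]{TRANSCENDENTAL VALUES OF POLYLOGARITHMS OF EVERY WEIGHT AT RATIONAL POINTS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been known since Weierstrass and St\"ackel that a transcendental function with rational Taylor coefficients may be algebraic at every algebraic point. The polylogarithms $\Li_k(z)=\sum_{n\geq1}z^n/n^k$ are expected to behave in the opposite way, but the approximation methods used to study their values give linear independence only over a fixed number field. We prove that, for every $k$ and for a positive proportion of the rational numbers $\a$ in any subinterval of $(-1,1)$, the numbers $1,\Li_1(\a),\ldots,\Li_k(\a)$ are linearly independent over the field of all algebraic numbers. In particular, $\Li_k(\a)$ is transcendental for these $\a$.
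\end{abstract}

\maketitle

\section{Introduction}

An analytic function is called \textit{transcendental} when it is not algebraic over $\C(z)$. Among the classical examples are the \textit{polylogarithms}
\[
\Li_k(z)=\sum_{n=1}^{\infty}\frac{z^n}{n^k}\qquad (|z|<1,\ k\geq 1),
\]
the first of which is $-\log(1-z)$.

By Lindemann's theorem, $\Li_1$ is transcendental at every nonzero algebraic point of the unit disc. No general principle lies behind this. Following Weierstrass, St\"ackel \cite{St} constructed transcendental functions which are algebraic at all algebraic points. Marques and Moreira \cite{MM}, answering a question of Mahler \cite{Ma}, found such functions which are entire, have rational coefficients, and take algebraic values nowhere else. One expects that the classical functions of analysis never behave like this, and the polylogarithms are the first test after the logarithm.

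\begin{question}\label{q1}
Let $k\geq2$. Does $\Li_k$ take a transcendental value at some algebraic point of the open unit disc?
\end{question}

Nikishin \cite{Ni} and Hata \cite{Ha} proved that $1,\Li_1(\a),\ldots,\Li_k(\a)$ are linearly independent over $\Q$ when the rational number $\a$ is small enough in terms of its height. David, Hirata-Kohno and Kawashima \cite{DHK} treated several points of a number field, and Kawashima \cite{Ka} recently treated a larger family of related periods. Sharper results for $k=2$ are in \cite{RV,Pr}, and lower bounds for the dimension spanned by the values at one point are in \cite{Ri,Mar}. In all these works the field of coefficients has finite degree, and the results weaken as that degree grows, so they give no transcendental value. Some such values come from explicit identities. For example, $\Li_2(z)+\Li_2(z/(z-1))=-\frac12\log^2(1-z)$ shows that one of two values is transcendental. For general $k$ we have found no answer to Question \ref{q1} in the literature. The survey \cite{Wa} discusses both St\"ackel's functions and the polylogarithms.

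We answer Question \ref{q1} for every $k$, with rational points. Say that a property holds for a \textit{positive proportion} of the rational numbers in an interval $I$ if there is $\delta>0$ such that, for all large $H$, it holds for at least $\delta H^2$ rational numbers in $I$ with denominator at most $H$.

\begin{theorem}\label{t1}
Let $k\geq2$ and let $I\subseteq(-1,1)$ be a nonempty open interval. For a positive proportion of the rational numbers $\a\in I$, the numbers
\[
1,\ \Li_1(\a),\ \Li_2(\a),\ \ldots,\ \Li_k(\a)
\]
are linearly independent over $\QQ$. In particular, $\Li_2(\a),\ldots,\Li_k(\a)$ are all transcendental.
\end{theorem}

More is true. Let $\LL$ be the $\QQ$-vector space spanned by $1$ and all logarithms of nonzero algebraic numbers. A \textit{multiple polylogarithm} of weight $w=k_1+\cdots+k_d$, where the $k_i$ are positive integers, is a function
\[
\Li_{k_1,\ldots,k_d}(z)=\sum_{n_1>\cdots>n_d\geq1}\frac{z^{n_1}}{n_1^{k_1}\cdots n_d^{k_d}}.
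\]

\begin{theorem}\label{t2}
Let $f_1,\ldots,f_r$ be multiple polylogarithms of weights $2\leq w_1<\cdots<w_r$. Let $W\subset\C$ be a finite-dimensional $\QQ$-vector space and let $I\subseteq(-1,1)$ be a nonempty open interval. For a positive proportion of the rational numbers $\a\in I$, no nontrivial $\QQ$-linear combination of $f_1(\a),\ldots,f_r(\a)$ belongs to $\LL+W$.
\end{theorem}

Theorem \ref{t1} follows, because $\Li_1(\a)$ is a transcendental element of $\LL$ for $\a\neq0$. By enlarging $W$ repeatedly, we also get rational numbers $\a_2,\a_3,\ldots$ in $I$ such that all the numbers $\Li_j(\a_i)$, $2\leq j\leq i$, are linearly independent over $\QQ$. The proof does not decide the nature of any given value, and the proportion it yields is very small.

We use no Pad\'e approximants. Instead we show that the exceptional $\a$ satisfy one fixed polynomial equation in the $p$-adic valuations of $\a$ and $1-\a$. In this paper, a \textit{polynomial} in infinitely many variables is a possibly infinite linear combination of monomials of bounded degree. It can be evaluated at any point with finitely many nonzero coordinates. A \textit{valuation polynomial} is a polynomial $G$, with complex coefficients, in variables $X_{i,p}$, where $i\in\{1,2,3\}$ and $p$ is prime. We write $G(n_1,n_2,n_3)$ for its value at $X_{i,p}=v_p(n_i)$. The following result, which makes no assumption on the size of the coefficients, then completes the argument.

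\begin{theorem}\label{t3}
Let $G$ be a valuation polynomial which is nonzero at some triple of pairwise coprime positive integers, and let $I\subseteq(0,1)$ be a nonempty open interval. Then $G(a,c-a,c)\neq0$ for a positive proportion of the reduced fractions $a/c\in I$.
\end{theorem}

Several earlier ideas enter the proof. That unit equations with many solutions force relations among polylogarithm values goes back to Zagier \cite{Za}. The expression of these values as polynomials in valuations and in a few unknown parameters rests on the work of Deligne and Goncharov \cite{DG}. It is a complex form of a construction familiar from the Chabauty--Kim method \cite{Ki,DW,Br}. Solutions of additive equations in integers without large prime factors were counted by the circle method in \cite{BS,LS}. The only transcendence results we use are those of Baker \cite{Ba} and Roy \cite{Ro}.

\section{The proof}

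Throughout, $p$ denotes a prime, $e(x)=e^{2\pi ix}$, and $\tau$ is the divisor function. Triples are multiplied coordinatewise. The first two subsections deduce Theorem \ref{t2} from Theorem \ref{t3}, and the other three prove Theorem \ref{t3}.

\subsection{Polylogarithms as polynomials in valuations}

Let $U=(U_p)$ and $V=(V_p)$ be variables of weight $1$. The point of the next statement is that neither the polynomials nor the number of parameters depends on $\a$.

\begin{proposition}\label{p1}
Let $k\geq1$. There are numbers $\lambda_p\in\log p+2\pi i\Q$, finitely many variables $\Gamma=(\Gamma_1,\ldots,\Gamma_m)$ of positive integer weights and, for each multiple polylogarithm $f$ of weight $w\leq k$, a polynomial $\Phi_f(U,V,\Gamma)$ with complex coefficients, such that
\begin{itemize}
\item[(i)] $\Phi_f$ is homogeneous of weight $w$;
\item[(ii)] $\Phi_f(U,U,0)=\pm\big(\sum_p\lambda_pU_p\big)^w/w!$;
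\item[(iii)] for each $\a\in\Q$ with $0<|\a|<1$, there is $\gamma\in\Q^m$ such that, for all these $f$,
\[
f(\a)=\Phi_f\big((v_p(\a))_p,\,(v_p(1-\a))_p,\,\gamma\big).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $A=A_0\oplus\cdots\oplus A_k$ be the free associative $\Q$-algebra on two letters $\mathsf e_0,\mathsf e_1$, graded by length, modulo the words of length greater than $k$. Let $\Lambda(z)\in A\otimes\C$ be the solution of
\[
\Lambda'(z)=\Big(\frac{\mathsf e_0}{z}+\frac{\mathsf e_1}{z-1}\Big)\Lambda(z),\qquad \Lambda(z)\sim z^{\mathsf e_0}\quad(z\to0^+),
\]
continued to $(-1,0)$ through the upper half of the unit disc. The coefficient of the word $\mathsf e_0^{k_1-1}\mathsf e_1\cdots \mathsf e_0^{k_d-1}\mathsf e_1$ in $\Lambda$ is $(-1)^d\Li_{k_1,\ldots,k_d}$. We use the following facts about mixed Tate motives over $\Q$.

\begin{itemize}
\item[(a)] (\cite[1.2--1.6 and 2.1--2.5]{DG}) The de Rham realization of such a motive $M$ is a graded $\Q$-vector space $\bigoplus M_n$, with $\Q(n)$ in degree $n$. It carries an action, functorial and compatible with tensor products, of the free graded Lie algebra with one generator $\partial_p$ of degree $1$ for each prime and one generator $\sigma_j$ in each odd degree $j\geq3$. On the Kummer extension of $\Q(0)$ by $\Q(1)$ attached to $x\in\Q^*$, the generator $\partial_p$ acts through $v_p(x)$. It acts by zero on the motives unramified at $p$, and each motive is unramified at almost all $p$.

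\item[(b)] (\cite[\S2]{DG}) There is a Lie series $\xi$ in these generators, with complex coefficients and independent of $M$, such that the comparison isomorphism identifies the Betti realization of $M$ with $\exp(\xi)\bigoplus_n(2\pi i)^nM_n$. This expresses the triviality over $\Q$ of the torsor of isomorphisms between the two fibre functors, whose group is an extension of $\mathbb G_m$ by a countable projective limit of unipotent groups.

\item[(c)] (\cite[\S\S4--5]{DG}) The linear span of the paths in $\mathbb P^1\setminus\{0,1,\infty\}$ from the unit tangent vector at $0$ to $\a$, modulo the $(k+1)$-st power of the augmentation ideal, is the Betti realization of a motive $M^{\a}$. Its de Rham realization is $A$, and the comparison sends our chosen path to $\Lambda(\a)$. The loops at the tangent vector give in the same way a motive $M^0$, which is unramified at every prime. Composition of paths is a morphism $M^{\a}\otimes M^0\to M^{\a}$ which induces the product of $A$.
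\end{itemize}

The quotient of $M^{\a}$ by the words of length at least $2$ is the extension of $\Q(0)$ by $\Q(1)^2$ with Kummer classes $\a$ and $1-\a$. Hence $\partial_p(1)=v_p(\a)\mathsf e_0+v_p(1-\a)\mathsf e_1$ in $M^{\a}$. Since $\partial_p$ is zero on $M^0$, the Leibniz rule shows that it acts on $M^{\a}$ as left multiplication by this element. Each $\sigma_j$ acts on $M^{\a}$ by some rational endomorphism of $A$ of degree $j$. By (b), there are $g_n\in A_n$ with
\begin{equation}\label{series}
\Lambda(\a)=\exp(\xi)\Big(1+\sum_{n=1}^k(2\pi i)^ng_n\Big).
\end{equation}

Let $\Gamma$ consist of the entries of a generic endomorphism of $A$ of degree $j$, with weight $j$, for each odd $j$ with $3\leq j\leq k$, and of the coordinates of a generic element of $A_n$, with weight $n$, for $1\leq n\leq k$. On the right side of (\ref{series}), replace $\sigma_j$ and $g_n$ by these generic objects, and $\partial_p$ by left multiplication by $U_p\mathsf e_0+V_p\mathsf e_1$. The coefficients of the result, with the signs $(-1)^d$, are polynomials $\Phi_f$ satisfying (i) and (iii).

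Let $\lambda_p$ be the coefficient of $\partial_p$ in $\xi$. Comparing the coefficients of $\mathsf e_0$ in (\ref{series}) for $\a=1/p$ gives $\lambda_p\in\log p+2\pi i\Q$. If $\Gamma=0$ and $V=U$, all our operators commute, so the right side of (\ref{series}) becomes $\exp\big((\mathsf e_0+\mathsf e_1)\sum_p\lambda_pU_p\big)$. This proves (ii).
\end{proof}

\subsection{Elimination of the parameters}

We need two transcendence theorems. Baker's theorem \cite[Theorem 2.1]{Ba} says that $\Q$-linearly independent logarithms of algebraic numbers are, together with $1$, linearly independent over $\QQ$. Roy's strong six exponentials theorem \cite{Ro} says that if $x_1,x_2\in\C$ are linearly independent over $\QQ$, and so are $y_1,y_2,y_3\in\C$, then some product $x_iy_j$ is not in $\LL$.

Keep the notation of Theorem \ref{t2} and apply Proposition \ref{p1} with $k=w_r$. Put $b=2+\dim W$ and fix a finite set $S$ of primes with $|S|>b+m+r$. Let $Z=(Z_p)_{p\in S}$ be variables of weight $1$, and put $\lambda(Z)=\sum_{p\in S}\lambda_pZ_p$. The letter $\varpi$ will range over all $\QQ$-linear maps $\C\to\QQ$ which vanish on $\LL+W$. We apply these maps to polynomials coefficient by coefficient.

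\begin{lemma}\label{l1}
For $w\geq2$, the common zeros in $\QQ^S$ of the forms $\varpi(\lambda(Z)^w)$ form a variety of dimension at most $b$.
\end{lemma}

\begin{proof}
Let $z\neq0$ be a common zero. Every tangent vector $y$ at $z$ satisfies $\lambda(z)^{w-1}\lambda(y)\in\LL+W$. If the tangent space had dimension greater than $b$, it would contain independent vectors $y_1,y_2,y_3$ with $\lambda(z)^{w-1}\lambda(y_j)\in\LL$. By Baker's theorem, $\lambda(z)$ is transcendental, and the $\lambda(y_j)$ are elements of $\LL$ which are linearly independent over $\QQ$. This contradicts Roy's theorem with $x_1=1$ and $x_2=\lambda(z)^{w-1}$.
\end{proof}

For $\a\in\Q$ with $0<|\a|<1$, write $|\a|=n_1/n_3$ and $1-\a=n_2/n_3$, where $\mathbf n(\a)=(n_1,n_2,n_3)$ is a triple of pairwise coprime positive integers. Call $\a$ \textit{exceptional} if a nontrivial $\QQ$-linear combination of $f_1(\a),\ldots,f_r(\a)$ lies in $\LL+W$.

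\begin{proposition}\label{p2}
There is a valuation polynomial $G$ which is nonzero at some pairwise coprime triple and satisfies $G(\mathbf n(\a))=0$ for every exceptional $\a$.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be the set of pairwise coprime triples of positive integers with no prime factor in $S$. Let $R$ be the ring of functions $\mathcal N\to\QQ$ given by valuation polynomials with algebraic coefficients. It is a nonzero reduced ring. So its localization $\K$ at a minimal prime ideal $\mathfrak p$ is a field.

Fix $j\leq r$. Introduce variables $T=(T_i)_{i<j}$, where $T_i$ has weight $w_j-w_i$. In $\Phi_{f_j}+\sum_{i<j}T_i\Phi_{f_i}$, make the substitutions
\[
U_p=V_p=-Z_p\quad(p\in S),\qquad U_p=X_{1,p}-X_{3,p},\quad V_p=X_{2,p}-X_{3,p}\quad(p\notin S),
\]
and apply $\varpi$. We obtain polynomials $F_{j,\varpi}\in R[Z,\Gamma,T]$. Give the elements of $R$ weight $0$. By (i) and (ii), all terms of $F_{j,\varpi}$ have weight at most $w_j$, and
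\begin{equation}\label{top}
F_{j,\varpi}=\pm\frac{\varpi(\lambda(Z)^{w_j})}{w_j!}+(\text{terms of degree less than $w_j$ in $Z$}).
\end{equation}
Let $\mathfrak a_j\subseteq R[Z,\Gamma,T]$ be the ideal that they generate.

By Lemma \ref{l1}, the quotient of $\QQ[Z]$ by the forms $\varpi(\lambda(Z)^{w_j})$ has a monomial basis with $O(N^b)$ elements of degree at most $N$. Use (\ref{top}) and induction on the degree in $Z$. Modulo $\mathfrak a_j$, every monomial of weight at most $N$ becomes an $R$-linear combination of products, of weight at most $N$, of a basis element and a monomial in $\Gamma,T$. There are $O(N^{b+m+r})$ such products, whereas there are $\gg N^{|S|}$ monomials in $Z$ of degree at most $N$. Taking $N$ large, we find a nonzero element of $\K[Z]$ in $\mathfrak a_j\K[Z,\Gamma,T]$.

Multiply these $r$ elements together, and then multiply by a suitable element of $R\setminus\mathfrak p$. This gives a nonzero $G_0\in R[Z]$ which lies in every $\mathfrak a_j$. Represent its coefficients by valuation polynomials which do not involve the primes of $S$, substitute $Z_p=X_{3,p}$, and put
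\[
G=G_0\prod_{p\in S}X_{3,p}.
\]
Since $G_0\neq0$, it is nonzero at some point of $\mathcal N\times\Z_{>0}^S$. So $G$ is nonzero at some pairwise coprime triple.

Now let $\a$ be exceptional. If some prime of $S$ does not divide $n_3$, then $G(\mathbf n(\a))=0$. Otherwise $v_p(\a)=v_p(1-\a)=-v_p(n_3)$ for all $p\in S$. There are an index $j$ and algebraic numbers $\beta_i$ with $f_j(\a)+\sum_{i<j}\beta_if_i(\a)\in\LL+W$. Evaluate $R$ at the part of $\mathbf n(\a)$ prime to $S$, and set $Z_p=v_p(n_3)$, $\Gamma=\gamma$ and $T_i=\beta_i$. All these values are algebraic, so evaluation commutes with $\varpi$. By (iii), every $F_{j,\varpi}$ vanishes at this point, and therefore so does $G_0$.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{t2} from Theorem \ref{t3}]
We may assume that $0\notin I$. If $I\subseteq(0,1)$, then $\mathbf n(a/c)=(a,c-a,c)$, and we apply Theorem \ref{t3} to $G$. If $I\subseteq(-1,0)$, write $\a/(\a-1)=a/c$, so that $\mathbf n(\a)=(a,c,c-a)$. We then apply Theorem \ref{t3} to $G$ with its last two arguments interchanged, and to the image of $I$ under $\a\mapsto\a/(\a-1)$.
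\end{proof}

\subsection{A transference lemma}

The solutions of $a+b=c$ form a very thin set of triples. The next lemma lets us pass from such a set to a whole product space.

Let $(\Omega,\mu)$ be a product of $n$ finite probability spaces in which every point has positive mass. For a set $J$ of indices, $\omega_J$ is the restriction of $\omega\in\Omega$ to $J$. For a signed measure $\nu$ on $\Omega$, we write $\nu_J$ for its marginal on $J$ and $\|\nu_J\|_1=\sum|\nu_J(\omega_J)|$. A function $\Omega\to\C$ has \textit{degree at most $D$} if it is a sum of functions which each depend on at most $D$ coordinates.

\begin{lemma}\label{l2}
Given positive integers $n,D,r$ and reals $C,\eta>0$, there is $\e>0$ with the following property, for every such $(\Omega,\mu)$. Let $\nu$ be a nonnegative measure on $\Omega$. For $1\leq a\leq r$, let $g_a$ have degree at most $D$, and let $\phi_a,\psi_a:\Omega\to[-C,C]$. Put $\mathcal E=\{\omega:\sum_a\phi_a(\omega)g_a(\omega)\neq0\}$. Suppose that $\nu(\mathcal E)\leq\e$ and that
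\begin{equation}\label{marg}
\|\nu_J-\mu_J\|_1\leq\e,\qquad\|(\phi_a\psi_b\nu)_J-\delta_{ab}\mu_J\|_1\leq\e
\end{equation}
for all $a,b$ and all $J$ with $|J|\leq2D$. Then $g_1,\ldots,g_r$ all vanish outside a set of $\mu$-measure at most $\eta$.
\end{lemma}

\begin{proof}
In this proof, implied constants depend only on $n,D,r,C$, and expectations refer to $\mu$. Put
\[
F(\omega)=\sum_{|J|\leq2D}\frac{\big(|\nu_J-\mu_J|+\sum_{a,b}|(\phi_a\psi_b\nu)_J-\delta_{ab}\mu_J|+(1_{\mathcal E}\nu)_J\big)(\omega_J)}{\mu_J(\omega_J)},
\]
so that $\E F=O(\e)$. A \textit{face} is a restriction $f=\omega_J$ with $|J|\leq D$. We identify it with the set of points which extend it, and put $\beta(f)=\E(F\mid f)$. By the definition of $F$, we have $\nu(\mathcal E\cap f)\leq\beta(f)\mu(f)$. Likewise, if $h$ depends on at most $D$ coordinates and $|h|\leq1$, then
\begin{equation}\label{cond}
\Big|\int_fh\,d\nu-\int_fh\,d\mu\Big|\leq\beta(f)\mu(f),\qquad
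\Big|\int_fh\phi_a\psi_b\,d\nu-\delta_{ab}\int_fh\,d\mu\Big|\leq\beta(f)\mu(f).
\end{equation}

Let $0<\theta<1$ be a constant to be chosen. Call a face $\omega_J$ \textit{heavy} if $\beta(\omega_J)>\theta^{D+1-|J|}$. Call a face or a point \textit{good} if none of its restrictions (including the face itself) is a heavy face. We take $\e$ so small, in terms of $\theta$, that the face with $J=\emptyset$ is good.

Let $f$ be a good face with index set $J$, so that $\beta(f)\leq\theta$. If $J'\not\subseteq J$ and $|J'|\leq D$, the independence of the coordinates gives
\[
\E\big(\beta(\omega_{J'})\mid f\big)=\beta(f_{J\cap J'})\leq\theta^{D+2-|J'|}.
\]
So, given $f$, the face $\omega_{J'}$ is heavy with probability at most $\theta$. Let $\mathcal B$ be the set of points which are not good. Summing over $J'$ and using (\ref{cond}), we obtain
\begin{equation}\label{bad}
\mu(\mathcal B)=O(\theta),\qquad\nu\big((\mathcal B\cup\mathcal E)\cap f\big)=O(\theta\mu(f))\quad\text{for every good face $f$}.
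\end{equation}

Consider families of functions $h_{a,J}(\omega_J)$, $|J|\leq D$, such that $h_a=\sum_Jh_{a,J}$ agrees with $g_a$ outside $\mathcal B$ for each $a$. Such a family exists by hypothesis. Take one, and let $M$ be the maximum of all the $|h_{a,J}|$. The function $\sum_a\phi_ah_a$ vanishes outside $\mathcal B\cup\mathcal E$ and is $O(M)$ everywhere. By (\ref{cond}) and (\ref{bad}), for every good face $f$,
\[
\E(h_b\mid f)=\frac1{\mu(f)}\int_f\psi_b\sum_a\phi_ah_a\,d\nu+O(\theta M)=O(\theta M).
\]
Since $h_b$ has degree at most $D$, its Hoeffding decomposition \cite{Ho} is
\[
h_b=\sum_{|J|\leq D}h'_{b,J},\qquad h'_{b,J}(\omega_J)=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\,\E(h_b\mid\omega_{J'}).
\]
Thus $h'_{b,J}=O(\theta M)$ on good faces. Redefine it to be $0$ on the other faces. This does not change the sums outside $\mathcal B$, so we get a new family of the same kind, with maximum $O(\theta M)$.

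Choose $\theta$ so small that this maximum is at most $M/2$ and that $\mu(\mathcal B)\leq\eta$. By iteration there are families with arbitrarily small maximum. Hence every $g_a$ vanishes outside $\mathcal B$.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}\label{s4}

Let $D\geq1$ bound the degree of $G$. We first fix some small primes.

Let $G(\mathbf n^*)\neq0$ with $\mathbf n^*$ pairwise coprime, and choose $i_0$ such that $n_i^*$ is odd for $i\neq i_0$. Delete from $G$ the monomials divisible by some $X_{i,p}X_{j,p}$ with $i\neq j$, or by some $X_{i,2}$ with $i\neq i_0$. This does not change the value at any pairwise coprime triple with $n_i$ odd for $i\neq i_0$, and we shall use only such triples. In particular $G$ remains nonzero.

Choose a monomial of $G$ of maximal degree. Let $P_i$ be the set of $p$ such that $X_{i,p}$ divides it, and add $2$ to $P_{i_0}$. The sets $P_1,P_2,P_3$ are finite and disjoint. Let $\mathcal R$ be the set of triples $\rho$ with $\rho_i=\prod_{p\in P_i}p^{a_p}$ and $1\leq a_p\leq D+1$. For any $\mathbf n$, the value $G(\rho\mathbf n)$ is a polynomial of degree at most $D$ in the $a_p$, in which the chosen monomial keeps its coefficient. Therefore
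\begin{equation}\label{grid}
\text{for every triple $\mathbf n$ there is $\rho\in\mathcal R$ with $G(\rho\mathbf n)\neq0$.}
\end{equation}
Fix distinct primes $\ell_1,\ell_2,\ell_3$ outside $P_1\cup P_2\cup P_3$, and let $Q$ be the product of the $\ell_i$ and of all the primes in the $P_i$. Note that $Q$ is even.

Next we fix the sizes. Choose positive reals with $x_1^*+x_2^*=x_3^*<1$ and $x_1^*/x_3^*\in I$. Choose compact intervals $E_i\subset(0,1)$ with $x_i^*$ in their interiors, so short that $\max E_i<2\min E_i$ and $x_1/x_3\in I$ on $E_1\times E_3$. A \textit{test function} is a finite sum of products $\chi_1(x_1)\chi_2(x_2)\chi_3(x_3)$, where $\chi_i$ is real, smooth and supported in $E_i$. For a test function $\chi$, put
\[
\langle\chi\rangle=\iint\chi(x_1,x_2,x_1+x_2)\,\frac{dx_1\,dx_2}{x_1x_2(x_1+x_2)}.
\]

Now let $H$ be large, and put $L=\log H$, $s=300D$ and $Y=H^{1/s}$. From here on, implied constants may depend on all the data chosen independently of $H$. Fix $3s$ disjoint closed intervals $I_{ij}\subset(1-\frac1{2s},1-\frac1{4s})$ of positive length, for $1\leq i\leq3$ and $1\leq j\leq s$. A \textit{configuration} is a choice of powers $Y_{ij}$ of $\ell_i$ with $\log Y_{ij}/\log Y\in I_{ij}$. There are $\gg L^{3s}$ configurations. We fix one, and all our estimates will be uniform in it.

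Let $\Omega_{ij}$ be the set of primes in $(Y_{ij},\ell_iY_{ij}]$, with the probability measure proportional to $(\log p)/p$. Let $(\Omega,\mu)$ be the product of these $3s$ spaces. For $\omega=(p_{ij})\in\Omega$, put $\Pi_i(\omega)=\prod_jp_{ij}$. With a large constant $C_0$, define
\[
M_i=\frac{H}{C_0\prod_jY_{ij}},\qquad\text{so that}\qquad Y^{1/4}\leq C_0M_i\leq Y^{1/2}.
\]
Let $\mathcal M$ be the set of pairwise coprime triples $\mathbf m$, prime to $Q$, with $M_i<m_i\leq2M_i$. Then $|\mathcal M|\gg M_1M_2M_3$.

For $\rho\in\mathcal R$ and $\mathbf m\in\mathcal M$, let $\mathcal T=\mathcal T(\rho,\mathbf m)$ be the set of $\omega\in\Omega$ for which there are integers $t_1,t_2,t_3$ with
\begin{equation}\label{sol}
n_i:=\ell_i^{t_i}\rho_im_i\Pi_i(\omega)\in HE_i\quad(i=1,2,3),\qquad n_1+n_2=n_3.
\end{equation}
The $t_i$ are unique. Since $H/C_0\leq m_i\Pi_i(\omega)\leq2\ell_i^sH/C_0$, we can fix $C_0$ so that $n_i\in HE_i$ forces $1\leq t_i\ll1$. Then the $n_i$ are pairwise coprime integers with $n_3\leq H$ and $n_1/n_3\in I$. By unique factorization, they determine $\rho$, $\mathbf m$, $\omega$ and the configuration.

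For $\omega\in\mathcal T$, put $x(\omega)=(n_1/H,n_2/H,n_3/H)$. For an even positive integer $d$, put
\[
\mathfrak S(d)=\prod_{p\mid d}\Big(1+\frac1{p-1}\Big)\prod_{p\nmid d}\Big(1-\frac1{(p-1)^2}\Big)>\frac12.
\]
To a test function $\chi$ we attach the signed measure supported on $\mathcal T$ given by
\[
\nu^{\chi}(\omega)=\frac{H\log\ell_1\log\ell_2\log\ell_3}{\mathfrak S(Qm_1m_2m_3)}\,\chi(x(\omega))\,\mu(\omega).
\]
The next proposition says that any $2D$ of the primes $p_{ij}$ are nearly independent of one another and of $x(\omega)$. The free powers of $\ell_i$ in (\ref{sol}) are there to remove the coupling between the sizes of these primes.

\begin{proposition}\label{p3}
Fix $\rho\in\mathcal R$, a test function $\chi$ and a set $J$ of at most $2D$ indices $(i,j)$. Then
\[
\sum_{\mathbf m\in\mathcal M}\big\|(\nu^{\chi})_J-\langle\chi\rangle\mu_J\big\|_1\ll\frac{M_1M_2M_3}{L}.
\]
\end{proposition}

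We prove this in the next subsection, and first finish the proof of Theorem \ref{t3}.

Fix a test function $\chi\geq0$ with $\langle\chi\rangle=1$. Let $\phi_a$ run through the monomials of degree at most $D$ in $\log x_1,\log x_2,\log x_3$. They are linearly independent on every nonempty open part of the plane $x_3=x_1+x_2$ in $\R_{>0}^3$. Indeed, continuation around the three complex lines $x_i=0$ changes the three logarithms by arbitrary multiples of $2\pi i$, and a nonzero polynomial cannot vanish on a coset of $(2\pi i\Z)^3$. So there are real linear combinations $\psi_b$ of the $\phi_a$ with $\langle\chi\phi_a\psi_b\rangle=\delta_{ab}$.

We regard $\phi_a$ and $\psi_b$ as functions on $\Omega$, through $x(\omega)$ on $\mathcal T$ and as zero elsewhere. They are bounded independently of $H$. Let $\e$ be given by Lemma \ref{l2} with $n=3s$ and $\eta=1/(2|\mathcal R|)$. Apply Proposition \ref{p3} to $\chi$ and to the $\chi\phi_a\psi_b$. For large $H$, at least half of the $\mathbf m\in\mathcal M$ are such that $\nu=\nu^{\chi}$ satisfies (\ref{marg}) for every $\rho\in\mathcal R$. Take such an $\mathbf m$. By (\ref{grid}), we can choose $\rho$ with
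\begin{equation}\label{many}
\mu\{\omega:G(\rho\,\mathbf m\,\Pi(\omega))\neq0\}\geq1/|\mathcal R|,
\end{equation}
where $\Pi=(\Pi_1,\Pi_2,\Pi_3)$.

For $\omega\in\Omega$ and $u\in\R^3$, let $\widetilde G(u,\omega)$ be the value of $G$ at
\[
X_{i,\ell_i}=\frac{u_i+\log H-\log(\rho_im_i)-\sum_j\log p_{ij}}{\log\ell_i},\qquad X_{i,p}=v_p(\rho_im_i)+\sum_jv_p(p_{ij})\quad(p\neq\ell_i).
\]
Apart from the terms in $u_i$, these expressions are sums of functions of single coordinates of $\omega$. Hence $\widetilde G$ is a polynomial of degree at most $D$ in $u$, and its coefficients $g_a(\omega)$ have degree at most $D$ on $\Omega$. For $\omega\in\mathcal T$, the choice $u_i=\log x_i(\omega)$ gives $X_{i,\ell_i}=t_i$, so
\[
\sum_a\phi_a(\omega)g_a(\omega)=G(n_1,n_2,n_3).
\]
For any $\omega\in\Omega$, another choice of $u$ makes all $X_{i,\ell_i}$ zero and gives the value $G(\rho\,\mathbf m\,\Pi(\omega))$. By (\ref{many}), the $g_a$ are not all zero on a set of $\mu$-measure greater than $\eta$. Lemma \ref{l2} therefore forces
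\[
\nu\{\omega\in\mathcal T:G(n_1,n_2,n_3)\neq0\}>\e.
\]

Each point has mass
\[
\nu(\omega)\ll\frac{HL^{3s}}{\prod_{i,j}Y_{ij}}\ll\frac{L^{3s}M_1M_2M_3}{H^2}.
\]
So we have found $\gg H^2/(L^{3s}M_1M_2M_3)$ solutions of (\ref{sol}) with $G(n_1,n_2,n_3)\neq0$. Summing over $\gg M_1M_2M_3$ triples $\mathbf m$ and $\gg L^{3s}$ configurations gives $\gg H^2$ distinct solutions. This proves Theorem \ref{t3}, given Proposition \ref{p3}.

\subsection{Proof of Proposition \ref{p3}}

We use the circle method. By linearity, we may assume that $\chi=\chi_1\chi_2\chi_3$ is a single product.

Let $F_i(n)$ be the $\mu$-probability that $\prod_{j:(i,j)\notin J}p_{ij}=n$. Put
\[
N_i=\prod_{j:(i,j)\notin J}Y_{ij},\qquad\Delta_i=H/N_i\leq Y^{2D+1/2}\leq H^{1/100}.
\]
Then $F_i$ is supported on $n\asymp N_i$, and $F_i(n)\ll L^s/N_i$. Let $B_i$ be the density of a sum of independent random variables, uniform on the intervals $[\log Y_{ij},\log(\ell_iY_{ij})]$ with $(i,j)\notin J$. It is a translate of a fixed Lipschitz function. Each of these intervals has length $\log\ell_i$, so
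\begin{equation}\label{per}
\sum_{t\in\Z}B_i(y-t\log\ell_i)=\frac1{\log\ell_i}\qquad(y\in\R).
\end{equation}
For positive integers $d$ and $\mathbf d=(d_1,d_2,d_3)$, define
\begin{align*}
S_i(\theta,d)&=\sum_nF_i(n)\chi_i(dn/H)e(dn\theta),\\
\kappa_i(x,d)&=\chi_i(x)B_i(\log(Hx/d))/x,\\
R(\mathbf d)&=\int_0^1S_1(\theta,d_1)S_2(\theta,d_2)\overline{S_3(\theta,d_3)}\,d\theta,\\
\mathfrak J(\mathbf d)&=\iint\kappa_1(x_1,d_1)\kappa_2(x_2,d_2)\kappa_3(x_1+x_2,d_3)\,dx_1\,dx_2.
\end{align*}
We claim that, for any fixed $c_0>0$,
\begin{equation}\label{key}
\frac1{\Delta_1\Delta_2\Delta_3}\sum_{\mathbf d}\big|HR(\mathbf d)-\mathfrak S(d_1d_2d_3)\mathfrak J(\mathbf d)\big|\ll L^{-2D-1},
\end{equation}
where the sum is over the pairwise coprime $\mathbf d$ with even product and $c_0\Delta_i\leq d_i\leq\Delta_i$.

Let us see that this suffices. Given $\mathbf m$, $\omega_J$ and $\mathbf t\in\Z^3$, put $d_i=\ell_i^{t_i}\rho_im_i\prod_{j:(i,j)\in J}p_{ij}$. By the definitions and by (\ref{per}),
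\[
(\nu^{\chi})_J(\omega_J)=\mu_J(\omega_J)\frac{\prod_i\log\ell_i}{\mathfrak S(Qm_1m_2m_3)}\sum_{\mathbf t}HR(\mathbf d),\qquad
\langle\chi\rangle=\Big(\prod_i\log\ell_i\Big)\sum_{\mathbf t}\mathfrak J(\mathbf d).
\]
By the choice of $C_0$, both sums may be restricted to the $\mathbf t$ with $1\leq t_i\ll1$ for which $\mathbf d$ occurs in (\ref{key}), with a suitable $c_0$. We have $\mathfrak S(d_1d_2d_3)=\mathfrak S(Qm_1m_2m_3)(1+O(Y^{-1/2}))$. Moreover $\mathbf d$ determines $(\mathbf m,\omega_J,\mathbf t)$, and $\mu_J(\omega_J)/(M_1M_2M_3)\ll L^{2D}/(\Delta_1\Delta_2\Delta_3)$. So (\ref{key}) implies the proposition.

To prove (\ref{key}), put $K=12s$. The major arcs consist of the points $\theta=r/q+\xi/H$ of $\R/\Z$ with $q\leq L^K$, $(r,q)=1$ and $|\xi|\leq L^K$. We shall often use the bound $\sum_{d\leq\Delta}(d,q)\leq\Delta\tau(q)$.

\medskip
\textit{The major arcs.} By the Siegel--Walfisz theorem \cite[Chapter 22]{Da}, the pair $(p_{ij}\bmod q,\log p_{ij})$ is uniformly distributed in $(\Z/q\Z)^*\times[\log Y_{ij},\log(\ell_iY_{ij})]$, with discrepancy smaller than any fixed negative power of $L$. Partial summation in one prime at a time gives
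\[
S_i(\theta,d)=\frac{c_q(d)}{\varphi(q)}\int\kappa_i(x,d)e(\xi x)\,dx+O(L^{-4K}),
\]
where $c_q$ is the Ramanujan sum. The functions $\kappa_i(\cdot,d)$ are supported in $E_i$ and have uniformly bounded variation, so the integral is $O((1+|\xi|)^{-1})$. By Plancherel's theorem, the major arcs contribute
\[
\big(\mathfrak J(\mathbf d)+O(L^{-2K})\big)\sum_{q\leq L^K}A(q)+O(L^{-K}),\qquad A(q)=\frac{c_q(d_1)c_q(d_2)c_q(d_3)}{\varphi(q)^2},
\]
to $HR(\mathbf d)$, and $\mathfrak J(\mathbf d)\ll1$. The function $A$ is multiplicative. Since the $d_i$ are pairwise coprime, it is supported on squarefree integers, and $A(p)$ is $1/(p-1)$ or $-1/(p-1)^2$ according as $p$ divides $d_1d_2d_3$ or not. Thus $\sum_{q\geq1}A(q)=\mathfrak S(d_1d_2d_3)$. As $|c_q(d)|\leq(d,q)$, we have
\[
\frac1{\Delta_1\Delta_2\Delta_3}\sum_{\mathbf d}|A(q)|\leq\frac{\tau(q)^3}{\varphi(q)^2}\ll q^{-3/2}.
\]
So the major arcs give the main term of (\ref{key}), with an error $O(L^{-K/2})$ on average.

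\medskip
\textit{The remaining arcs.} Let $\|\cdot\|$ be the distance to the nearest integer. Put
\[
\mathcal S_i(\theta)=\frac1{\Delta_i}\sum_{c_0\Delta_i\leq d\leq\Delta_i}|S_i(\theta,d)|,\qquad h_N(\theta)=\min_{q\geq1}\max\{q,N\|q\theta\|\}.
\]
Outside the major arcs we have $h_H(\theta)>L^K$. So it remains to prove that
\begin{equation}\label{minor}
H\int_{h_H(\theta)>L^K}\mathcal S_1\mathcal S_2\mathcal S_3\,d\theta\ll L^{-2D-1}.
\end{equation}
We use the two bounds
\begin{equation}\label{two}
\int_0^1|S_i(\theta,d)|^2\,d\theta\ll\frac{L^s}{N_i},\qquad S_i(\theta,d)\ll L^s\big(h_{N_i}(d\theta)^{-1/2}+H^{-1/6}\big).
\end{equation}
The first follows from Parseval's identity. For the second, recall Vinogradov's bilinear estimate (see \cite[Chapter 25]{Da}): if $(r,q)=1$ and $|\vartheta-r/q|\leq q^{-2}$, and if $|a_m|,|b_n|\leq1$, then
\[
\sum_{m\leq M}\sum_{n\leq N}a_mb_ne(mn\vartheta)\ll MN\Big(\frac1q+\frac1M+\frac1N+\frac q{MN}\Big)^{1/2}(\log 2qMN)^{1/2}.
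\]
Remove $\chi_i$ from $S_i$ by Mellin inversion. Split the primes which define $F_i$ into two groups of at least $149D$ primes, so that each group has product greater than $H^{1/3}$. Write $h=h_{N_i}(d\theta)$. Dirichlet's theorem gives coprime $r,q$ with $q\leq2N_i/h$ and $|qd\theta-r|\leq h/(2N_i)$, and then $q\geq h$ by the definition of $h$. The proof of the bilinear estimate, by the Cauchy--Schwarz inequality, gives it for arbitrary coefficients with the factor $MN$ replaced by $(MN\sum|a_m|^2\sum|b_n|^2)^{1/2}$. In our case this factor is $O(L^{s/2})$, and the second bound follows.

Suppose first that $h_H(\theta)>H^{1/10}$. For $d\leq\Delta_1$ we have $h_H(\theta)\leq\Delta_1h_{N_1}(d\theta)$. So (\ref{two}) gives $\mathcal S_1(\theta)\ll L^sH^{-9/200}$. It also gives $\int_0^1\mathcal S_2\mathcal S_3\,d\theta\ll L^sH^{-99/100}$. Hence these $\theta$ contribute $O(L^{2s}H^{-7/200})$ to the left side of (\ref{minor}).

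Finally, let $\mathfrak N$ be the set where $L^K<h_H(\theta)\leq H^{1/10}$. For $\theta\in\mathfrak N$, let $q=q(\theta)$ attain the minimum $h=h_H(\theta)$, and let $r$ be the integer nearest to $q\theta$. Then $(r,q)=1$. For $d\asymp\Delta_i$, put $g=(d,q)$, $q'=q/g$ and $r'=dr/g$. Then $(r',q')=1$ and
\[
\max\{q',N_i|q'd\theta-r'|\}\asymp h/g\leq H^{1/10}.
\]
For a given $d\theta$, only one reduced fraction makes the left side $O(H^{1/10})$. Indeed, two such fractions satisfy $|r'q''-r''q'|\ll H^{1/5}/N_i$, which is less than $1$ for large $H$. This has two consequences.

First, $h_{N_i}(d\theta)\asymp h/g$. By (\ref{two}), and since $q\leq h$,
\begin{equation}\label{sup}
\tau(q)\mathcal S_1(\theta)\ll L^s\tau(q)^2h^{-1/2}\ll L^{s-K/3}\qquad(\theta\in\mathfrak N).
\end{equation}

Second, $r'/q'$ modulo $1$ is determined by $d\theta$ modulo $1$. Consider the $d$ points $\theta\in\R/\Z$ with a given value of $d\theta$, and fix $g\mid d$. If such a point lies in $\mathfrak N$ and has $(d,q)=g$, then $q=gq'$ is determined, and so is $r$ modulo $q'$. Each fraction $r/q$ belongs to at most one of the points, because $|\theta-r/q|\leq H^{-9/10}<1/(2d)$. So there are at most $g$ such points. Summing $1/g$ over them and over $g\mid d$, and using the fact that $S_i(\cdot,d)$ has period $1/d$, we get
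\[
\int_{\mathfrak N}\frac{|S_i(\theta,d)|^2}{(d,q(\theta))}\,d\theta\leq\frac{\tau(d)}d\int_0^1|S_i(\theta,d)|^2\,d\theta\ll\frac{\tau(d)L^s}H.
\]
By the Cauchy--Schwarz inequality, $\mathcal S_i(\theta)^2\leq\tau(q)\Delta_i^{-1}\sum_d|S_i(\theta,d)|^2/(d,q)$. Hence
\[
\int_{\mathfrak N}\frac{\mathcal S_i(\theta)^2}{\tau(q(\theta))}\,d\theta\ll\frac{L^{s+1}}H\qquad(i=2,3).
\]
Together with (\ref{sup}), this shows that $\mathfrak N$ contributes $O(L^{2s+1-K/3})=O(L^{1-2s})$ to the left side of (\ref{minor}). This proves (\ref{minor}), and with it (\ref{key}) and Proposition \ref{p3}. The proofs of Theorems \ref{t3}, \ref{t2} and \ref{t1} are now complete.
\qed

\end{document}
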